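# One clean point forces finite-time blow-up in viscous surface waves with surfactant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional incompressible Navier–Stokes equations in a periodic layer whose free surface carries a non-diffusing surfactant. We prove that every sufficiently small smooth datum leads to a finite-time singularity if the surfactant is present but vanishes at some point. There is no external forcing, and the surface remains a nearly flat graph up to the singular time. For data of arbitrary size with a clean point, we rule out global smooth solutions with bounded velocity, concentration and geometry.

## 1. Introduction

Let $\mathbb T$ be a flat two-dimensional torus. The fluid occupies $\Omega(t)=\{x\in\mathbb T\times\mathbb R:-1<x_3<\eta(x',t)\}$. Its free surface $\Gamma(t)$ has outer normal $n$ and carries a concentration $c\ge0$. Write $\mathbb Du=\nabla u+\nabla u^T$, $S(u,p)=\mathbb Du-pI$, $P=I-n\otimes n$ and $D_t=\partial_t+u\cdot\nabla$. The equations are

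$$
\begin{aligned}
&D_tu=\operatorname{div}S(u,p),\quad \operatorname{div}u=0 &&\text{in }\Omega(t),\\
&S(u,p)n=\operatorname{div}_\Gamma(\sigma(c)P)-g\eta n &&\text{on }\Gamma(t),\\
&\partial_t\eta=u\cdot(-\nabla\eta,1),\quad D_tc+c\operatorname{div}_\Gamma u=0&&\text{on }\Gamma(t),\\
&u=0&&\text{on }\{x_3=-1\}.
\end{aligned}\tag{1.1}
$$

Here $g\ge0$, and $\sigma\in C^\infty([0,\infty))$ is any function with $\sigma>0$ and $\sigma'<0$. The term $\operatorname{div}_\Gamma(\sigma P)$ is the sum of the capillary and Marangoni forces. System (1.1) is the model of Tice and Wu [1] with both diffusivities set to zero, in which case the bulk concentration decouples.

*Admissible data* are smooth triples $(u_0,\eta_0,c_0)$ with $\operatorname{div}u_0=0$, $u_0=0$ on the bottom, $\eta_0>-1$, $\int\eta_0=0$ and $c_0\ge0$. A *smooth solution* is $C^\infty$ up to the boundary for $t>0$, with $u,c,\eta,\nabla\eta,\nabla^2\eta$ continuous up to $t=0$. Throughout, $\alpha=2/3$.

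**Theorem 1.** *For every small $\delta>0$ there is $\varepsilon_0>0$ with the following property. Admissible data with*
$$\|u_0\|_{L^\infty}+\|\eta_0\|_{C^{1,\alpha}}+\|c_0\|_{L^\infty}<\varepsilon_0$$
*generate a maximal smooth solution on $[0,T_*)$, unique in the class of Proposition 8.1, and:*

1. *$\|\eta(t)\|_{C^{1,\alpha}}\le\delta$ and $\|c(t)\|_{L^\infty}\le\delta$ for all $t<T_*$.*
2. *If $M=\int_{\Gamma(0)}c_0>0$ and $c_0$ vanishes at some point, then $T_*\le T(M)<\infty$ and*
$$\limsup_{t\uparrow T_*}\big(\|\nabla^2u(t)\|_{L^\infty}+\|\nabla p(t)\|_{L^\infty}\big)=\infty .$$

For example, any sufficiently dilute smooth patch of surfactant placed on a flat layer at rest produces a singularity. No symmetry is assumed, and the derivatives of $u_0$ and $c_0$ need not be small. Planar flows are included.

**Theorem 2.** *Let admissible data of any size have $c_0\not\equiv0$ and $\min c_0=0$. Then there is no global smooth solution with*
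$$\sup_t\big(\|u\|_{L^\infty}+\|\eta\|_{C^2}+\|c\|_{L^\infty}\big)<\infty\quad\text{and}\quad\inf_{x',t}\eta>-1 .$$

### Previous results

*With surface diffusion.* Bothe, Prüss and Simonett [3] proved local well-posedness for a two-phase model. Kim and Tice [2] (insoluble surfactant) and Tice and Wu [1] (soluble surfactant) proved global existence and exponential decay near equilibria with positive concentration.

*Without diffusion.* Thess, Spirn and Jüttner [4] found finite-time singularities in a reduced model with a flat surface, no inertia and linear $\sigma$. For planar flow this model is the complex Burgers equation, and its singularities are well understood [5–8]. For axisymmetric flow they were studied numerically by Escudier, Temprano-Coleto and Stone [9]. To my knowledge, no such singularity had been proved with inertia or with a deformable surface.

*Other singularities.* The known singularities specific to free-boundary Navier–Stokes flow are splashes, in which the surface touches itself [10–12]. The interior blow-up of OpenAI (see Lei and Ren [13]) uses a specially constructed force. The singularity in Theorem 1 needs no force and no self-contact, and it occurs for arbitrarily small data.

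We do not determine the blow-up profile, and we do not prove that first derivatives blow up, as the reduced models predict.

### Method

A zero of $c$ persists as long as the solution is smooth. We show that a solution that lives long enough must nevertheless have $c>0$ everywhere.

Positivity comes from De Giorgi's method with truncated entropies, which Caffarelli and Vázquez [14] used for the fractional porous medium equation; that equation is the flat, inertialess model. The main work is to control the full system knowing only that $c$ is bounded, so that no bound on $\nabla u$ is available. We estimate $u$ by duality (§3), remove inertia by a change of variables (§4), and prove that the surface stays flat in $C^{1,\alpha}$ (§5). Section 6 proves positivity, and §7 proves the theorems. Section 8 gives the local theory, which is degenerate where $c=0$.

## 2. Energy and relaxation

Along a surface particle, $c$ times the area element is constant. Hence $M=\int_\Gamma c$ is conserved, and

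$$\min c_0=0\ \Longrightarrow\ \min c(t)=0\ \text{ for as long as the solution is smooth.}\tag{2.1}$$

Also $\int\eta=0$ for all $t$. For solenoidal $\phi$ vanishing on the bottom,

$$\frac d{dt}\int_\Omega u\cdot\phi=\int_\Omega\Big(u\cdot D_t\phi-\tfrac12\mathbb Du:\mathbb D\phi\Big)-\int_\Gamma\big(\sigma(c)\operatorname{div}_\Gamma\phi+g\eta\,n\cdot\phi\big).\tag{2.2}$$

As in [1, 2], put $\zeta_r(s)=\sigma(s)-s\int_r^s\sigma'(z)z^{-1}dz$ for $r>0$. Then $\zeta_r-s\zeta_r'=\sigma$ and $\zeta_r\ge\sigma(r)$, while $\zeta_r\le\sigma(0)$ on $[0,r]$. Taking $\phi=u$ gives

$$\frac d{dt}\Big(\frac12\int_\Omega|u|^2+\frac g2\int_{\mathbb T}\eta^2+\int_\Gamma\zeta_r(c)\Big)+\frac12\int_\Omega|\mathbb Du|^2=0.\tag{2.3}$$

Korn's inequality $\|u\|_{H^1}\le C\|\mathbb Du\|_{L^2}$ holds uniformly when the slope is bounded and the depth is bounded below.

**Lemma 2.1.** *Consider smooth solutions on $[0,1]$ with $\eta_k$ bounded in $C^{1,\alpha}$, depth uniformly bounded below, $c_k$ uniformly bounded, mass $M$, and $\|u_k\|_{L^2_tH^1}\to0$. Then $\eta_k\to0$ in $C_tC^1$. If also $c_k$ is bounded in $L^2_tH^{1/2}(\mathbb T)$, then $c_k\to M/|\mathbb T|$ in $L^2_{t,x'}$.*

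*Proof.* We argue along subsequences. Since $\partial_t\eta_k\to0$ in $L^2$, we have $\eta_k\to\eta_\infty$ in $C_tC^1$, with $\eta_\infty$ independent of time. Fix $0\le\vartheta\in C_c^\infty(0,1)$ of integral one. Let $\bar\sigma>0$ be the weak-$*$ limit of $\int\vartheta\,\sigma(c_k)\,dt$.

Use in (2.2) the field $\vartheta(t)\big(\theta'(x_3)\nabla f(x'),-\theta(x_3)\Delta f(x')\big)$, where $\theta=0$ near $-1$. All terms containing $u_k$ tend to zero. Taking $\theta=1$ near the surfaces gives
$$\int_{\mathbb T}\bar\sigma\,\frac{\nabla\eta_\infty\cdot\nabla\psi}{\sqrt{1+|\nabla\eta_\infty|^2}}+g\eta_\infty\psi=0$$
for all $\psi$ of mean zero. The choice $\psi=\eta_\infty$ gives $\eta_\infty=0$. Taking next $\theta=x_3$ near $0$ gives $\int\bar\sigma\Delta f=0$, so $\bar\sigma$ is constant.

The density $\tilde c_k=c_k\sqrt{1+|\nabla\eta_k|^2}$ satisfies $\partial_t\tilde c_k=-\operatorname{div}'(\tilde c_ku_k')\to0$ in $L^2_tH^{-1}$. Under the extra hypothesis, the Aubin–Lions lemma gives a time-independent strong limit $c_\infty$. Then $\sigma(c_\infty)=\bar\sigma$, so $c_\infty$ is constant. ∎

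## 3. Integrability of the velocity

Let $L^r_{\rm ul}$ denote the supremum of the space-time $L^r$ norms over time intervals of length at most one. In §§3–6 the solution is smooth on a closed interval $[0,T]$ and satisfies

$$\|\eta(t)\|_{C^{1,\alpha}}\le\delta,\quad c\le K,\quad\|u\|_{L^8_{\rm ul}}\le1,\quad\|u(0)\|_{L^{400}}+\|u\|_{L^2(0,T;H^1)}\le\varepsilon.\tag{H}$$

Here $\delta\le\delta_0$ is small, and $\varepsilon$ is small in terms of $\delta$ and $K$. Constants $C,\kappa>0$ may depend on $K$, but not on $T,\delta,\varepsilon$ or on higher norms of the solution. We write $o(1)$ for quantities that tend to zero with $\varepsilon$, uniformly in the solution and in $T$.

We use the following maximal regularity theorem. Let $D=\mathbb T\times(-1,0)$, $\Sigma=\{y_3=0\}$, $1<r\le2$ and $s=1-1/r$. Let $\mathbb B_r=W^{s/2,r}_tL^r(\Sigma)\cap L^r_tW^{s,r}(\Sigma)$, normed through extension by zero in time. Let $\mathcal W$ be the dual of $\{\zeta\in W^{1,r'}(D):\zeta|_\Sigma=0\}$. On time intervals of length at most $2$, the problem
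$$\partial_tv-\operatorname{div}S(v,q)=F,\quad\operatorname{div}v=E,\quad S(v,q)e_3|_\Sigma=H,\quad v|_{y_3=-1}=0,\quad v(0)=0,$$
with $E(0)=0$, has a unique solution, and

$$
\begin{aligned}
&\|\partial_tv\|_{L^r}+\|(\nabla v,q)\|_{L^r_tW^{1,r}}+\|(\nabla v,q)|_\Sigma\|_{\mathbb B_r}\\
&\qquad\le C\big(\|F\|_{L^r}+\|E\|_{L^r_tW^{1,r}}+\|\partial_tE\|_{L^r_t\mathcal W}+\|H\|_{\mathbb B_r}\big).
\end{aligned}\tag{MR}
$$

For the infinite layer this is due to Saito [15]. In the periodic case one solves for a dense set of data, one Fourier mode at a time. The estimate follows by applying the layer estimate to $\chi(y'/R)(v,q)$, with $\chi$ a cutoff, and letting $R\to\infty$.

**Lemma 3.1.** *There is $\delta_0>0$ such that, if $\sup_t\|\eta\|_{C^{1,\alpha}}\le\delta_0$, this theorem remains true on $\Omega(t)$ in each of the following cases:*

* *$r=400/399$, $E=0$, $H=0$, and $\partial_t$ is replaced by $\partial_t+b\cdot\nabla$, where $\|b\|_{L^5_{t,x}}+\|\partial_t\eta\|_{L^5_{t,x'}}\le\delta_0$;*
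* *$r=2$ and $\eta$ is independent of time.*

*Proof.* Flatten the domain by $\Phi(y)=y+\bar\eta e_3$. Here $\bar\eta$ is the mollification of $\eta$ at scale $|y_3|$ by an even kernel, cut off near the bottom. Then
$$|\nabla\bar\eta|+|y_3|^{1-\alpha}|\nabla^2\bar\eta|\le C\delta_0,\qquad\|\partial_t\bar\eta\|_{L^5}+\|y_3\nabla\partial_t\bar\eta\|_{L^5}\le C\delta_0 .$$
It suffices to show that the transformed operator is an $O(\delta_0)$ perturbation of the flat one.

We use two inequalities. First, $\||y_3|^{\alpha-1}f\|_{L^r}\le C\|f\|_{W^{1,r}}$, because $(1-\alpha)r<1$. Second, by the parabolic Sobolev inequality, the left side of (MR) controls $\nabla v$ in $L^{r_1}_{t,y}$, where $1/r_1=1/r-1/5$.

The perturbation in $F$ is bounded pointwise by
$$C\delta_0\big(|\nabla^2v|+|\nabla q|+|y_3|^{\alpha-1}|\nabla v|\big)+C\big(|b|+|\partial_t\bar\eta|\big)|\nabla v|,$$
so it is small.

The perturbation in $E$ is $Q:\nabla v=\operatorname{div}(Q^Tv)$, with $Q=I-\operatorname{cof}\nabla\Phi$. It is small in $L^r_tW^{1,r}$ by the first inequality. Its time derivative is $\operatorname{div}(Q^T\partial_tv)+\partial_tQ:\nabla v$. By Hardy's inequality, the $\mathcal W$ norm of the last term is at most $C\|y_3\,\partial_tQ:\nabla v\|_{L^r}$, which is small by the second inequality.

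Finally, multiply the stress condition by the rotation taking $n$ to $e_3$. The perturbation in $H$ is then $Q_1(\nabla\eta)\nabla v$, with $Q_1$ smooth and $Q_1(0)=0$. The inequality $\|\nabla f\|_\infty\le C\|f\|_{L^2}^{1/4}\|f\|_{C^{1,\alpha}}^{3/4}$ shows that $\nabla\eta$ is $O(\delta_0)$ in $C^{1/8}_t$. So in both cases $Q_1(\nabla\eta)$ is a small multiplier on $\mathbb B_r$. ∎

Define
$$m(t)=1+\|u(t)\|^2_{L^{200}(\Omega)}+\|u(t)\|_{L^{100}(\Gamma)}.$$

**Proposition 3.2.** *Under (H), $\|u\|_{L^{200}_{\rm ul}}=o(1)$ and $\|m\|_{L^{100}_{\rm ul}}\le C$.*

*Proof.* Integration along vertical lines gives, for $k\ge2$,
$$\int_\Gamma|u|^k\le C_k\|u\|_{L^{2k-2}}^{k-1}\|\nabla u\|_{L^2}.\tag{3.1}$$
With $k=5$ this shows that $\partial_t\eta$ is $o(1)$ in $L^5_{\rm ul}$. By interpolation, so is $u$.

Fix $t_1\le T$ and put $t_0=\max(0,t_1-2)$ and $r=400/399$. Given $F\in L^r$, use Lemma 3.1 backward in time on $(t_0,t_1)$ to solve
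$$-D_t\phi-\operatorname{div}S(\phi,q)=F,\quad\operatorname{div}\phi=0,\quad S(\phi,q)n=0,\quad\phi(t_1)=0,$$
with $\phi=0$ on the bottom. Let $\vartheta\equiv1$ if $t_0=0$. Otherwise let $\vartheta$ be a cutoff with $\vartheta(t_0)=0$ and $\vartheta=1$ on $[t_1-1,t_1]$. By (2.2),
$$\iint\vartheta\,u\cdot F=\vartheta(t_0)\int u\cdot\phi\,\Big|_{t_0}+\iint\vartheta'u\cdot\phi-\int\vartheta\int_\Gamma(\sigma\operatorname{div}_\Gamma\phi+g\eta\,n\cdot\phi).$$
Now $\|F\|_{L^r}$ controls $\phi$ in $C_tL^r\cap L^{8/7}_{t,x}$, and it controls $\nabla\phi|_\Gamma$ in $L^1$. So the right side is at most $C\|F\|_{L^r}$, and $\|u\|_{L^{400}_{\rm ul}}\le C$. Interpolation with (H), and (3.1) with $k=100$, finish the proof. ∎

## 4. Removing inertia

For $s\in\mathbb R$ write $\mathcal C^s=B^s_{\infty,\infty}$, and let $\Delta_j$ be the Littlewood–Paley blocks. We regard functions on $\mathbb T$ as periodic functions on $\mathbb R^2$.

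Let $0\le\chi\le1$ be a radial cutoff, equal to $1$ for $|z|\le1/16$ and supported in $|z|\le1/8$. Define
$$G=(\Delta I-\nabla^2)\frac{\chi(z)|z|}{8\pi}.$$
This matrix is divergence-free. Near $0$ it equals the Stokeslet $\frac1{8\pi}\big(\frac I{|z|}+\frac{z\otimes z}{|z|^3}\big)$, and it is a fundamental solution of the Stokes system up to a $C_c^\infty$ error. Convolution with $G$ maps $\mathcal C^s$ to $\mathcal C^{s+2}$. Put
$$W=2\theta(x_3)\,G*(1_\Omega u),$$
where $\theta$ is smooth, $\theta=1$ for $x_3\ge-1/2$, and $\theta=0$ for $x_3\le-3/4$.

Inertia enters the surface velocity through $\partial_tW$, for which we have no Hölder bound. The next lemma absorbs it into a motion of space. The construction is modelled on the paracontrolled ansatz of [16].

**Lemma 4.1.** *There is a smooth family of diffeomorphisms $\Theta=\mathrm{id}+w$ of $\mathbb T\times\mathbb R$ such that*
$$\sup_t\|w\|_{\mathcal C^{1.95}}=o(1),\qquad\|\partial_t\Theta-\nabla\Theta\,\partial_tW\|_{\mathcal C^{0.9}}\le Cm(t).$$

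*Proof.* Bernstein's inequality gives $\|W\|_{\mathcal C^{1.97}}\le C\|u\|_{L^{100}(\Omega)}$. Away from the bottom,
$$\partial_t(1_\Omega u)+\nabla(1_\Omega p)=\operatorname{div}\big[\mathbb D(1_\Omega u)-1_\Omega u\otimes u+(u\otimes n+n\otimes u+\sigma P)\delta_\Gamma\big]-g\eta n\,\delta_\Gamma .$$
Convolution with $G$ annihilates gradients, and $\|f\delta_\Gamma\|_{\mathcal C^{-1.02}}\le C\|f\|_{L^{100}(\Gamma)}$. Hence $\|\partial_tW\|_{\mathcal C^{-0.03}}\le Cm$.

Thus $\beta_j(t)=\|\Delta_jW\|_\infty$ satisfies
$$\beta_j(0)+\|\beta_j\|_{L^{100}_{\rm ul}}\le o(1)2^{-1.97j},\qquad\|\beta_j'\|_{L^{100}_{\rm ul}}\le C2^{0.03j}.$$
Integrating $(\beta_j^{100})'$ gives $\sup_t\|W\|_{\mathcal C^{1.95}}=o(1)$.

Since the solution is smooth, $\partial_tW=2\theta\,G*(1_\Omega D_tu-\operatorname{div}(1_\Omega u\otimes u))$ lies in $L^\infty(0,T;\mathcal C^1)$. So a sufficiently high frequency truncation $\tilde W$ of $W$ satisfies $\|\partial_t(W-\tilde W)\|_{\mathcal C^{0.9}}\le1$. It is smooth in $(x,t)$ and obeys the same bounds as $W$.

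Write Bony's decomposition as $af=T_af+T_fa+\Pi(a,f)$. We use the standard bounds [17, §2.8]:

* $T:L^\infty\times\mathcal C^s\to\mathcal C^s$;
* $T:\mathcal C^{-s'}\times\mathcal C^s\to\mathcal C^{s-s'}$ for $s'>0$;
* $\Pi:\mathcal C^{-s'}\times\mathcal C^s\to\mathcal C^{s-s'}$ for $s>s'$.

Solve
$$w=\tilde W+\sum_kT_{\partial_kw}\tilde W_k$$
by contraction in $\mathcal C^{1.95}$. The solution is $o(1)$ in that norm. It has bounded spectrum and is smooth in $(x,t)$.

Differentiating in time and absorbing the term $T_{\partial_k\partial_tw}\tilde W_k$ gives $\|\partial_tw\|_{\mathcal C^{-0.03}}\le Cm$. Moreover,
$$\partial_tw-(I+\nabla w)\partial_t\tilde W=\sum_k\Big(T_{\partial_k\partial_tw}\tilde W_k-T_{\partial_t\tilde W_k}\partial_kw-\Pi(\partial_t\tilde W_k,\partial_kw)\Big).$$
Each term on the right is $O(m)$ in $\mathcal C^{0.92}$. ∎

The surface $\Theta(\Gamma)$ is the graph of a function $h(a,t)$, $a\in\mathbb T$. We have $\|h-\eta\|_\infty=o(1)$. Each of $\|h\|_{C^{1,\alpha}}$ and $\|\eta\|_{C^{1,\alpha}}$ is at most twice the other, plus $o(1)$. Set
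$$Z(a)=\Theta^{-1}(a,h(a)),\quad J=|\partial_1Z\times\partial_2Z|,\quad B=\nabla\Theta(Z),\quad N=(-\nabla h,1),\quad\varrho=c(Z)J.$$
Then $Z$ parametrizes $\Gamma$, and $Z-(a,0)$ is $O(\delta)$ in $C^{1,\alpha}$. The images of the surface particles move with velocity $V=(\partial_t\Theta+\nabla\Theta\,u)(Z)$. Therefore

$$\partial_th=N\cdot V,\qquad\partial_t\varrho+\operatorname{div}(\varrho V')=0,\tag{4.1}$$

where $V'$ is the horizontal part of $V$. A subscript $b$ will denote evaluation at $b$ or at $Z(b)$.

**Proposition 4.2.** *We have $V=V_0+R$, where*
$$V_0(a)=-\frac1{4\pi}\,\mathrm{p.v.}\!\int\chi(a-b)\frac{(a-b,\ h(a)-h(b))}{|Z(a)-Z(b)|^3}\,\sigma_bJ_b\,db,$$
$$\|R\|_{\mathcal C^{0.6}}\le Cm,\qquad|N(a)\cdot(R(a)-R(a_0))|\le Cm\,|a-a_0|^{0.9}.$$

*Proof.* Say that a kernel supported in $|a-b|\le1$ has *class $\gamma$*, where $0.02<\gamma\le1$, if $|k(a,b)|\le C|a-b|^{\gamma-2}$ and
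$$|k(a,b)-k(a_0,b)|\le C|a-a_0|^\gamma|a_0-b|^{-2}\quad\text{for }|b-a_0|\ge2|a-a_0|.$$
Such a kernel maps $L^{100}$ to $\mathcal C^{\gamma-0.02}$. To see this, split the integral at $|b-a_0|=2|a-a_0|$ and use Hölder's inequality.

Green's formula for the Stokes system at a boundary point [18, Ch. 2] reads
$$\tfrac12u(x)=\int_\Gamma G(z)\,Sn\,dS_y-\frac3{4\pi}\int_\Gamma\chi\,\frac{z\,(z\cdot n)(z\cdot u)}{|z|^5}\,dS_y-G*(1_\Omega D_tu)+\dots,$$
where $z=x-y$. The dots are integrals of $u$ over $\Omega$ and $\Gamma$ against smooth kernels.

On $\Gamma$ we have $2G*(1_\Omega D_tu)=\partial_tW+2G*\operatorname{div}(1_\Omega u\otimes u)$, and the last term is $O(m)$ in $\mathcal C^{0.97}$. The gravity term and all errors caused by cutoffs have kernels of class $1$.

Integrate the tension term by parts. Since $\operatorname{div}G=0$, near $z=0$ we have
$$2P_{jk}\partial_kG_{ij}=-2n_jn_k\partial_kG_{ij}=-\frac1{4\pi}\Big(\frac{z_i}{|z|^3}-\frac{3z_i(z\cdot n)^2}{|z|^5}\Big).$$
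The boundary term on a small circle about $x$ tends to zero by oddness. With $z=Z(a)-Z(b)$, we obtain
$$(u+\partial_tW)(Z(a))=-\frac1{4\pi}\,\mathrm{p.v.}\!\int\chi(a-b)\frac z{|z|^3}\sigma_bJ_b\,db+\mathcal K(a)+O_{\mathcal C^{0.9}}(m),$$
where
$$\mathcal K(a)=\frac3{4\pi}\int\chi(a-b)\frac{z\,(z\cdot n_b)\;z\cdot(\sigma n-2u)_b}{|z|^5}\,J_b\,db .$$

By Lemma 4.1, $V=B(u+\partial_tW)(Z)+O_{\mathcal C^{0.9}}(m)$. Also
$$B(a)z-(a-b,\,h(a)-h(b))=\Big[B(a)-\int_0^1\nabla\Theta(Z(b)+sz)\,ds\Big]z .$$
The bracket is $0.95$-Hölder in $(a,b)$ and vanishes for $a=b$, so it contributes a kernel of class $0.95$. Hence $R=B\mathcal K+O_{\mathcal C^{0.9}}(m)$.

We have $|z\cdot n_b|\le C|z|^{1+\alpha}$ and $|\nabla_a(z\cdot n_b)|\le C|z|^\alpha$. So the kernel of $\mathcal K$ has class $\alpha$, which proves the first bound on $R$.

For the second bound, note that $B^TN$ is a bounded multiple of $n$ and that $B\in\mathcal C^{0.95}$. It therefore suffices to prove
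$$|n_a\cdot(\mathcal K(a)-\mathcal K(a_0))|\le Cmd,\qquad d=|a-a_0|\le1 .$$
Keep $n_a$ fixed. For $a'$ on the segment $[a_0,a]$, put $z=Z(a')-Z(b)$. Then
$$|n_a\cdot z|\le C|z|(d+|z|)^\alpha,\qquad|\nabla_{a'}(n_a\cdot z)|\le Cd^\alpha .$$
So the region $|b-a_0|\le2d$ contributes at most $Cmd^{2\alpha-0.02}\le Cmd$. Outside it, the $a'$-gradient of the kernel of $n_a\cdot\mathcal K(a')$ is $O(|z|^{2\alpha-3})=O(|z|^{-5/3})$. This belongs locally to $L^{100/99}$, so the outer region also contributes at most $Cmd$. ∎

## 5. The surface stays flat

**Proposition 5.1.** *Assume (H) and $c\le\delta$. Then for $j\ge1$,*
$$2^{(1+\alpha)j}\|\Delta_jh(t)\|_\infty\le C\big(\|h(0)\|_{C^{1,\alpha}}+\delta^2+2^{-j/5}\big).$$

*Proof.* Let $\Lambda=(-\Delta)^{1/2}$, and set
$$\tau(a,b)=h(b)-h(a)-\nabla h(a)\cdot(b-a),$$
$$k(a,b)=\frac{\chi(a-b)}{4\pi}\Big(\frac{\sigma_bJ_b}{|Z(a)-Z(b)|^3}-\frac{\sigma(0)}{|a-b|^3}\Big).$$
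Then $|\tau|\le C\delta|a-b|^{1+\alpha}$ and $|k|+|a-b||\nabla_ak|\le C\delta|a-b|^{-3}$. By (4.1) and Proposition 4.2,
$$\partial_th+\tfrac{\sigma(0)}2\Lambda h=\mathcal E+N\cdot R+O_{\mathcal C^{0.9}}(1),\qquad\mathcal E(a)=\int\tau(a,b)k(a,b)\,db .$$

Fix $a_0$. Put $d=|a-a_0|$ and $e(r)=\int_{|b-a_0|>r}(b-a_0)k(a_0,b)\,db$. Split the integrals for $\mathcal E(a)$ and $\mathcal E(a_0)$ at $|b-a_0|=2d$. The inner parts are $O(\delta^2d^\alpha)$. In the outer part, use the bound on $\nabla_ak$ and the identity
$$\tau(a,b)-\tau(a_0,b)=\tau(a,a_0)-(\nabla h(a)-\nabla h(a_0))\cdot(b-a_0).$$
This gives
$$\mathcal E(a)-\mathcal E(a_0)=-(\nabla h(a)-\nabla h(a_0))\cdot e(2d)+O(\delta^2d^\alpha).$$
Also $|e(2d)-e(2^{-j})|\le C\delta(1+|\log(2^jd)|)$. Together with Proposition 4.2, this shows that
$$(\mathcal E+N\cdot R)(a)=\lambda-\nabla h(a)\cdot\xi+O\big(\delta^2d^\alpha(1+|\log(2^jd)|)+md^{0.9}\big),$$
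where the scalar $\lambda$ and the vector $\xi=e(2^{-j})+R'(a_0)$ do not depend on $a$.

Write $h_j=\Delta_jh$, and choose $a_0$ where $|h_j|$ is maximal. We may assume $h_j(a_0)\ge0$, the other sign being symmetric. Apply $\Delta_j$ at $a_0$. The drift $\xi$ drops out because $\nabla h_j(a_0)=0$. Hence
$$\partial_th_j(a_0)+\tfrac{\sigma(0)}2\Lambda h_j(a_0)\le C\delta^22^{-\alpha j}+Cm\,2^{-0.9j}.$$

We next use the frequency-localized maximum principle of Wang and Zhang [19], which has a short proof here. Take a Schwartz function $\omega\ge0$ of integral one whose spectrum lies in a small ball. Then $\omega(2^j\cdot)*h_j=0$ and $|z|^{-3}\ge\kappa2^{3j}\omega(2^jz)$. Therefore
$$2\pi\Lambda h_j(a_0)=\int\frac{h_j(a_0)-h_j(a_0-z)}{|z|^3}\,dz\ge\kappa2^jh_j(a_0).$$

Thus, for almost every $t$,
$$\tfrac d{dt}\|h_j\|_\infty+\kappa2^j\|h_j\|_\infty\le C\delta^22^{-\alpha j}+Cm\,2^{-0.9j}.$$
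By Proposition 3.2, $\int_0^te^{-\kappa2^j(t-s)}m(s)\,ds\le C2^{-0.99j}$. The claim follows because $1.89-(1+\alpha)>1/5$. ∎

## 6. Upper and lower bounds for the surfactant

**Proposition 6.1.** *Assume (H). Then $c$ is bounded in $L^2_tH^{1/2}$ on unit time intervals, uniformly. Moreover, for each $k\in(0,K]$ there is $\nu=\nu(k,K)>0$ such that the following hold, with $Q_t=\mathbb T\times[\max(0,t-1),t]$.*

* *(a) If $c(0)\le k$ and $|\{c>k\}\cap Q_t|\le\nu$, then $c(t)\le4k$.*
* *(b) If $t\ge1$ and $|\{c<4k\}\cap Q_t|\le\nu$, then $c(t)\ge k$.*

*Proof.* **Step 1: truncated entropies.** Fix a level $\ell>0$, and let $A$ be either $\{\varrho>\ell\}$ or $\{\varrho<\ell\}$. Put
$$\varphi=(\varrho-\ell)1_A,\qquad F=\big(\varrho\log(\varrho/\ell)-\varrho+\ell\big)1_A .$$
The function $F$ is comparable to $\varphi^2$, with constants depending on $\ell$ and $K$. This remains true where $\varrho=0$. Differentiating along the flow of $V'$ gives
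$$\frac d{dt}\int F=\int\nabla\varphi\cdot V'.$$

In $V_0'$, replace $Z(a)-Z(b)$ by $\nabla Z(b)(a-b)$, and call the result $V_1$. The difference has a kernel of class $\alpha$, so $\|V'-V_1\|_{\mathcal C^{0.6}}\le Cm$. By Besov duality,
$$\Big|\int\nabla\varphi\cdot(V'-V_1)\Big|\le Cm\|\varphi\|_{W^{2/5,1}}.$$

For an injective linear map $L$ and $z\in\mathbb R^2\setminus\{0\}$, we have $\operatorname{div}(z/|Lz|^3)=-1/|Lz|^3$. Introduce the even kernels
$$k_b(z)=\frac{J_b\,\chi(z)}{4\pi|\nabla Z(b)z|^3}.$$
Integrate by parts in $a$, writing $\nabla\varphi(a)=\nabla_a(\varphi_a-\varphi_b)$, and then symmetrize in $(a,b)$. This gives
$$\int\nabla\varphi\cdot V_1=\frac12\iint(\varphi_a-\varphi_b)\big(\sigma_ak_a(a-b)-\sigma_bk_b(a-b)\big)+O(\|\varphi\|_{L^1}).$$
For smooth $\varphi$ the terms on small circles vanish in the limit by oddness. The Lipschitz case follows by approximation.

Since $J$ and $\nabla Z$ are bounded in $C^\alpha$,
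$$\sigma_ak_a-\sigma_bk_b=\big[\sigma(\varrho_a/J_b)-\sigma(\varrho_b/J_b)\big]k_b+O(|a-b|^{\alpha-3}).$$
Now $\sigma'\le-\kappa$ on the relevant range, and $(\varphi_a-\varphi_b)(\varrho_a-\varrho_b)\ge(\varphi_a-\varphi_b)^2$. The error contributes at most $C\|\varphi\|_{W^{1/3,1}}$. Using also $\|\varphi\|_{L^2}^2\le C\|\varphi\|_{L^1}$, we get
$$\frac d{dt}\int F+\kappa\|\varphi\|_{H^{1/2}}^2\le Cm\|\varphi\|_{W^{2/5,1}}.$$

Split the double integral defining the last norm at $|a-b|=r$. Its integrand vanishes unless $a$ or $b$ lies in $A$. Cauchy–Schwarz and the embedding $H^{1/2}\subset L^4$ give
$$\|\varphi\|_{W^{2/5,1}}\le C\big(|A|^{1/2}r^{1/10}+|A|^{3/4}r^{-2/5}\big)\|\varphi\|_{H^{1/2}}\qquad(r\le|\mathbb T|^{1/2}).$$
Choosing $r=|A|^{1/2}$ and using Young's inequality, we arrive at

$$\frac d{dt}\int F+\kappa\|\varphi\|^2_{H^{1/2}}\le Cm^2|A|^{11/10}.\tag{6.1}$$

Take $\ell=2K$ and $A=\{\varrho<\ell\}=\mathbb T$. This bounds $\varrho$ in $L^2_tH^{1/2}$ on unit intervals. The same bound follows for $c$, since $\alpha>1/2$.

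**Step 2: iteration.** We may assume $|J-1|\le1/10$. For (a), use $A_i=\{\varrho>(3-2^{-i})k\}$. For (b), use $A_i=\{\varrho<(2+2^{-i})k\}$. In both cases $|A_0\cap Q_t|\le C\nu$.

Let $\varphi_i$ be the corresponding truncations. In case (a) they vanish at time $0$, and we extend them by zero to negative times. With $t_i=t-2^{-i}$, put
$$Y_i=\sup_{[t_i,t]}\|\varphi_i\|_{L^2}^2+\int_{t_i}^t\|\varphi_i\|^2_{H^{1/2}}.$$
Integrate (6.1) and average the starting time over $[t_i,t_{i+1}]$. With constants now depending on $k$,
$$Y_{i+1}\le C2^i\int_{t_i}^t\|\varphi_{i+1}\|_{L^2}^2+C\int_{t_i}^tm^2|A_{i+1}|^{11/10}.$$

For $i=0$ this gives $Y_1\le C\nu^{1/2}$. For $i\ge1$, on $[t_i,t]$ we have
$$|A_{i+1}|\le C4^iY_i,\qquad\|\varphi_{i+1}\|_{L^2}^2\le C|A_{i+1}|^{1/2}\|\varphi_i\|^2_{H^{1/2}}.$$
Hence $Y_{i+1}\le C8^i(Y_i^{3/2}+Y_i^{11/10})$. If $\nu$ is small, then $Y_i\to0$. So $\varrho(t)\le3k$ in case (a), and $\varrho(t)\ge2k$ in case (b). ∎

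## 7. Proofs of the theorems

**Proof of Theorem 1.** Local existence and uniqueness are given by Proposition 8.1 below. Move the initial time slightly forward, so that the solution is smooth there and still satisfies the smallness condition. By (2.3) with $r=\varepsilon_0$, as long as $\|\eta\|_{C^{1,\alpha}}\le\delta$,
$$\sup_t\|\nabla\eta\|_{L^2}^2+\int\|u\|_{H^1}^2\,dt\le C\varepsilon_0.\tag{7.1}$$

Suppose that on $[0,T]$ we have $\|\eta\|_{C^{1,\alpha}}\le\delta$, $c\le\delta$ and $\|u\|_{L^8_{\rm ul}}\le1$. Then (H) holds with $K=1$ and $\varepsilon=C\sqrt{\varepsilon_0}$. We improve all three bounds, first fixing $\delta$ small and then taking $\varepsilon_0$ small.

* Proposition 3.2 gives $\|u\|_{L^8_{\rm ul}}\le1/2$.
* Take $k=\delta/8$. Conservation of mass gives $|\{c>k\}\cap Q_t|\le C\varepsilon_0/k$. So $c\le\delta/2$ by Proposition 6.1(a).
* Choose $j_0$ with $2^{-j_0/5}\le\delta^2$. For $j\ge j_0$ use Proposition 5.1. For $j<j_0$ use $\|h\|_\infty=o(1)$, which follows from (7.1) and the Lipschitz bound. Together these give $\|\eta\|_{C^{1,\alpha}}\le C\delta^2+o(1)\le\delta/2$.

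By continuity, the three bounds hold on $[0,T_*)$. This proves part 1.

For part 2, suppose that solutions of mass $M>0$ with a clean point exist on arbitrarily long time intervals. By (7.1) and the pigeonhole principle, we can select unit time intervals on which $\|u\|_{L^2_tH^1}\to0$. By Proposition 6.1 and Lemma 2.1, $c\to\bar c=M/|\mathbb T|$ in $L^2$ on these intervals.

Proposition 6.1(b) with $k=\bar c/8$ now gives $c\ge\bar c/8$ at the end of one of them. This contradicts (2.1). Hence $T_*\le T(M)<\infty$. The blow-up of $\|\nabla^2u\|_\infty+\|\nabla p\|_\infty$ follows from Proposition 8.1. ∎

**Proof of Theorem 2.** Suppose such a solution exists. By (2.3) and Korn's inequality, $\int_0^\infty\|u\|^2_{H^1}dt<\infty$. Lemma 2.1 gives $\eta(t)\to0$ in $C^1$, and hence in $C^{1,\alpha}$ by the $C^2$ bound. Since $u$ is bounded, (H) holds from a suitable late time onward, with $K=\sup c$. Lemma 2.1 and Proposition 6.1 do not require $c$ to be small, so they contradict (2.1) as before. ∎

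## 8. Local existence and continuation

Let $X_0:\bar D\to\overline{\Omega(0)}$ be a smooth volume-preserving diffeomorphism that fixes the bottom. It exists by the Dacorogna–Moser theorem [20]. Let $v,q$ be the Lagrangian velocity and pressure, and set
$$X=X_0+\int_0^tv,\quad A=\operatorname{cof}\nabla X,\quad\mathbb D_Av=\nabla v\,A^T+A\,\nabla v^T,\quad\mathcal T=(\mathbb D_Av-qI)A .$$

In this section $N=\partial_1X\times\partial_2X$ on $\Sigma$. Then $c=\mu/|N|$ for a fixed smooth function $\mu(y')\ge0$. Define
$$\Psi(y',\nabla'X)=\psi(y',N)=\int_1^{|N|}\sigma(\mu/s)\,ds,\qquad\mathcal F(X)=\operatorname{div}'\Psi'-gX_3N,$$
where $\Psi'$ is the derivative in $\nabla'X$. System (1.1) becomes

$$\mathcal N(v,q):=\big(\partial_tv-\operatorname{div}\mathcal T,\ A:\nabla v,\ \mathcal Te_3|_\Sigma\big)=(0,0,f),\tag{8.1}$$

with $f=\mathcal F(X)$, $v(0)=v_0$, and $v=0$ on the bottom.

Because $\sigma>0$, $\sigma'<0$ and $\mu\ge0$, the function $\psi$ is convex in $N$. Therefore

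$$\int_\Sigma\Psi''[\nabla'w,\nabla'w]\ge2\int_\Sigma\partial_N\psi\cdot(\partial_1w\times\partial_2w)\ge-C\|\partial_N\psi\|_{C^1}\|w\|^2_{H^{1/2}}.\tag{8.2}$$

The last step uses $\int_\Sigma b\,dw_i\wedge dw_j=\int_Ddb\wedge dw_i\wedge dw_j$ for extensions vanishing on the bottom. Inequality (8.2) replaces coercivity, which fails where $c=0$.

Write $\bar\partial$ for horizontal derivatives, and $|f|_k=\sum_{i\le k}\|\bar\partial^if\|_{L^2(D)}$. Put $\mathbb B=\mathbb B_2$ and
$$\|z\|_{\mathbb G}=\|z\|_{L^2_tH^1}+\|z|_\Sigma\|_{\mathbb B},\qquad\|(v,q)\|_{\mathbb E}=\|\partial_tv\|_{L^2_{t,y}}+\|v\|_{L^\infty_tH^1}+\|(\nabla v,q)\|_{\mathbb G}.$$
The norms $\mathbb B^l,\mathbb G^l,\mathbb E^l,H^{1,l}$ include up to $l$ additional horizontal derivatives.

**Proposition 8.1.** *Admissible data with $\|\eta_0\|_{C^{1,\alpha}}\le\delta_0$ have a smooth solution for a short time. It is unique among solutions with $(v,q)\in\bigcap_l\mathbb E^l$ locally in time.*

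*Suppose it exists on $[0,T_*)$ with $T_*<\infty$, that $\|\eta\|_{C^{1,\alpha}}\le\delta_0$ there, and that $\nabla^2u$ and $\nabla p$ are bounded near $T_*$. Then it extends beyond $T_*$.*

*Proof.* **Step 1: prescribed traction.** Let $L$ be $\mathcal N$ with $X$ frozen at $X_0$. By Lemma 3.1, $L$ is invertible from $\mathbb E$ onto the data space of (MR), with a bound depending only on $\|X_0\|_{C^2}$. Initial values are handled by subtracting an extension. Horizontal difference quotients give invertibility on $\mathbb E^l$.

The data norm of $(\mathcal N-L)(v,q)$ is bounded by a sum of terms

$$\|az\|_{\mathbb G^l}+\big\||\partial_t(av)|_l\big\|_{L^2_t}.\tag{8.3}$$

Here $z$ is $\nabla v$ or $q$, and $a=\mathsf p(\nabla X)-\mathsf p(\nabla X_0)$ for a polynomial $\mathsf p$. The space $H^{1,3}$ is an algebra and a multiplier for $|\cdot|_3$. Also $a\in H^1_tH^{1,3}$ and $a(0)=0$, so $a$ is $O(T^{1/6})$ in $C^{1/3}_tH^{1,3}$. Thus $\mathcal N-L$ and its derivative are $O(T^{1/6})$ on bounded subsets of $\mathbb E^3$.

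For small $T$ and $\|f\|_{\mathbb B^3}\le1$, contraction gives a solution $(v,q)=\mathcal Sf$ of (8.1). It is bounded in $\mathbb E^3$ and Lipschitz in $f$, and the derivative of $\mathcal N$ is uniformly invertible there.

The map $\mathcal N$ is polynomial in $(\nabla X_0,v,q)$ and commutes with simultaneous horizontal translations. Apply the implicit function theorem with the translation as a parameter, and differentiate in that parameter. For $l\ge4$, on every interval $(0,t)\subset(0,T)$, this gives

$$\|(v,q)\|_{\mathbb E^l}\le C_l\|f\|_{\mathbb B^l}+C_l\big(\|(v,q)\|_{\mathbb E^{l-1}}\big).\tag{8.4}$$

**Step 2: a gain of one derivative.** Let $\mathcal J$ be an even horizontal mollifier at a small scale, or the identity. Suppose $(v,q)\in\bigcap_l\mathbb E^l$ solves (8.1) with $f=\lambda\mathcal J\mathcal F(\mathcal JX)$ and $0\le\lambda\le1$. We claim that

$$|\nabla X(t)|_{l+2}\le C\big(1+\|(v,q)\|_{\mathbb E^l(0,t)}\big).\tag{8.5}$$

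The constant depends only on $l$, the data, Korn's constant, $\|(\nabla X,\bar\partial\nabla X)\|_\infty$, and the $L^2_t$ norm of $\beta(t)=1+\|(\nabla v,q)\|_\infty$.

Put $k=l+2$, $w=\bar\partial^kX$ and $Y=1+|\nabla X|_k$. Apply $\bar\partial^k$ to (8.1) and test with $w$. We estimate the terms using Moser's inequalities in the horizontal variables.

* *Inertia.* This term equals $\frac d{dt}\int\bar\partial^kv\cdot w-\|\bar\partial^kv\|_{L^2}^2$. We have $|\int\bar\partial^kv\cdot w|\le C|v|_{k-1}Y$.
* *Viscosity.* The leading term equals $\frac14\frac d{dt}\|\mathbb D_Aw\|_{L^2}^2+O(\beta Y^2)$.
* *Commutators.* The $L^2$ norm of $\bar\partial^k\mathcal T-(\mathbb D_A\partial_tw-\bar\partial^kq\,I)A$ is at most $C(|(\nabla v,q)|_{k-1}+\beta Y)$.
* *Pressure.* Since $\det\nabla X=1$, we have $A:\nabla\bar\partial X=0$. Hence $A:\nabla w=-[\bar\partial^{k-1},A]:\nabla\bar\partial X$ and $|A:\nabla w|_1\le CY$. After one integration by parts, the pressure term is at most $C|q|_{k-1}Y$.
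* *Boundary.* Move $\mathcal J$ onto $w$, and evaluate $\Psi$ at $\mathcal JX$. Then $\bar\partial^k\Psi'=\Psi''\nabla'\mathcal Jw+\mathcal R$, with $\|\mathcal R\|_{H^{1/2}}\le CY$. Pair $\mathcal R$ with $\nabla'\mathcal Jw\in H^{-1/2}$, and use (8.2) for the leading part. The differentiated gravity term is $O(Y)$ in $H^{-1/2}$. Altogether, $\int_\Sigma\bar\partial^kf\cdot w\le CY^2$.

The $\mathbb E^l$ norm controls $\sup_t|v|_{k-1}$ and the $L^2_t$ norm of $|(\nabla v,q)|_{k-1}$. Korn's and Gronwall's inequalities now give (8.5).

**Step 3: existence.** The trace theorem and Moser's inequality give

$$\|f(t)\|_{H^{l+1/2}}\le C(1+|\nabla X|_{l+2}),\qquad\|\partial_tf\|_{L^2_tH^{l-1/2}}\le C\big(1+\|(v,q)\|_{\mathbb E^l}\big).\tag{8.6}$$

Take $l=3$. By (8.5) and (8.6), $f$ is bounded in $L^\infty_tH^{7/2}\cap H^1_tH^{5/2}\subset H^{1/2}_tH^3$. Hence $\|f\|_{\mathbb B^3}\le CT^{1/8}<1$ for small $T$, independently of $\lambda$ and $\mathcal J$.

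When $\mathcal J$ is a mollifier, the map $f\mapsto\mathcal J\mathcal F(\mathcal JX[\mathcal Sf])$ is compact on the unit ball of $\mathbb B^3$. It therefore has a fixed point, by the Leray–Schauder theorem.

Next use $L^2_tH^{l+1/2}\cap H^1_tH^{l-3/2}\subset\mathbb B^l$. For $l\ge1$, (8.6) gives

$$\|f\|^2_{\mathbb B^l(0,t)}\le C\int_0^t|\nabla X|^2_{l+2}+C\big(1+\|(v,q)\|^2_{\mathbb E^{l-1}}\big).\tag{8.7}$$

By induction on $l$, (8.4), (8.5), (8.7) and Gronwall's inequality bound every $\mathbb E^l$ norm on the same time interval. As $\mathcal J$ tends to the identity, the tractions converge in $\mathbb B^3$ along a subsequence. The limit gives a solution.

For fixed $\mu$, the existence time depends only on $\|X_0\|_{C^2}$ and $\|(\nabla X_0,v_0)\|_{H^{1,5}}$.

**Step 4: uniqueness.** Let $\xi$ be the difference of two flow maps, and let $\mathsf d$ be the $\mathbb E^3$ norm of the difference of the solutions. The difference solves the system linearized at the first solution, up to quadratic terms. In those terms, the factor with more derivatives is bounded a priori.

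Step 2 with $w=\bar\partial^k\xi$, $k\le5$, therefore gives $\sup_t|\nabla\xi|_5\le C\mathsf d$. As in Step 3, the tractions then differ by at most $CT^{1/8}\mathsf d$ in $\mathbb B^3$. Step 1 gives $\mathsf d\le CT^{1/8}\mathsf d$, so $\mathsf d=0$ for small $T$.

**Step 5: smoothness for $t>0$.** Add the dilation $t\mapsto\lambda t$ as a parameter in Step 1. If $(t\partial_t)^if\in\bigcap_l\mathbb B^l$ for $i\le i_0$, then $(t\partial_t)^i(v,q)\in\bigcap_l\mathbb E^l$ for $i\le i_0$. Since $\partial_tf=\mathcal F'(X)v$, induction gives this for all $i_0$.

So for $t>0$ the surface and $u|_\Gamma$ are smooth, and $(D_t^iu,D_t^ip)\in H^2\times H^1$ for all $i$. Each such pair solves a stationary Stokes problem with smooth Dirichlet data. The sources involve only $D_t^{i+1}u$ and pairs of lower index. Elliptic regularity, with induction on the Sobolev order and on $i$, gives smoothness.

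**Step 6: continuation.** Use smooth Lagrangian coordinates based at a positive time. Under the hypotheses, $\nabla X$, $\nabla v$ and $q$ are bounded in $W^{1,\infty}$ up to $T_*$, and $\partial_tv$ is bounded. By interpolation, $\nabla v$ is $\frac12$-Hölder in time. By the stress condition, so is $q|_\Sigma$.

Freeze the coefficients at $t_0=T_*-\tau$. In (8.3), $\partial_ta$ is now bounded in $W^{1,\infty}$, and $a(t_0)=0$. For $l\le5$, Moser's inequality gives
$$\|\partial_ta\|_{L^2_tH^{1,l}}+\sup_t|\partial_ta|_l\le C\|(v,q)\|_{\mathbb E^l}+C(t_0),$$
$$\|az\|_{\mathbb G^l}\le C\|a\|_{C^{1/3}_tW^{1,\infty}}\|z\|_{\mathbb G^l}+C\|a\|_{C^{1/3}_tH^{1,l}},$$
$$|\partial_t(av)|_l\le C\big(|\partial_ta|_l+|v|_l+\tau|\partial_tv|_l+|a|_l\big),$$
with $C$ independent of $t_0$. So (8.3) is at most $C\tau^{1/6}\|(v,q)\|_{\mathbb E^l}+C(t_0)$.

The norm of $L^{-1}$ on $\mathbb E$ is also independent of $t_0$, and commuting $\bar\partial^l$ with $L$ costs $C(t_0)\|(v,q)\|_{\mathbb E^{l-1}}$. Fixing $\tau$ small, we obtain (8.4) for $1\le l\le5$ on every interval $(t_0,t)$ with $t<T_*$.

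The $\mathbb E^0$ norm is bounded by hypothesis. The induction in Step 3 therefore bounds $(v,q)$ in $\mathbb E^5(t_0,T_*)$. Hence the existence time starting from $(X(t),v(t))$ stays bounded below as $t\uparrow T_*$. By uniqueness, the solution extends. ∎
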